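\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\newtheorem{observation}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bdy}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\OB}{\operatorname{OB}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\surg}{\rightsquigarrow}
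\newcommand{\NI}{\noindent}

\begin{document}

\title{On maximal contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the link of the singularity $x^2+y^3+z^{15}$ can be reached from every closed connected contact three-manifold by Legendrian surgeries. Thus the Weinstein cobordism relation has a greatest element in dimension three, and every four-dimensional Liouville domain embeds into a filling of one fixed contact manifold. This behavior turns out to be typical: the boundary of the complement of a smooth ample curve $D$ in a projective surface is such a greatest element if and only if $K\cdot D>0$. The constructions are based on open books and relations among Dehn twists.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

A four-dimensional {\em Weinstein cobordism} is an exact symplectic cobordism assembled from handles of index at most two. Attaching a two-handle changes the contact boundary by Legendrian surgery. We write $Y\preceq Y'$ if there is a Weinstein cobordism with negative end $Y$ and positive end $Y'$. By \cite{CE}, asking for a Stein cobordism gives the same relation. Such cobordisms are produced by many familiar operations, for instance:
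\begin{itemize}
\item adding right-handed Dehn twists to the monodromy of an open book
\item deforming an isolated surface singularity to a simpler one
\item smoothing the nodes of an ample divisor.
\end{itemize}
In each case $Y'$ appears to be more complicated than $Y$. The purpose of this paper is to determine how far this impression can be trusted.

In \cite{GS}, Ganatra and Siegel asked for a notion of complexity of Liouville domains which can only grow under Liouville embeddings. They built one from rational curves, and computed it for complements of hypersurfaces in $\CP^n$, where it recovers the total degree once this is at least $n+1$. They also noted that rational curves say nothing about domains such as products of Riemann surfaces of positive genus, and proposed higher genus curves as a source of further obstructions. At the same time, Moreno and Zhou \cite{MZ} defined related invariants which depend only on the contact boundary, and which sort contact manifolds into infinitely many levels respected by exact cobordisms. One naturally wonders whether such hierarchies continue upward forever.

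\begin{definition}
A closed contact manifold $Y$ is {\em maximal} if $Y'\preceq Y$ for every closed contact manifold $Y'$ of the same dimension.
\end{definition}

\begin{question}\label{q:max}
Does there exist a maximal contact manifold?
\end{question}

\NI To our knowledge this question goes back to Wendl (see \cite{La} for a discussion), and has not been answered in any dimension $\geq 3$. The following is known.
\begin{itemize}
\item At the other end of the order, an overtwisted three-manifold lies below every connected contact three-manifold \cite{EH}. There is also an infinite hierarchy of nonfillable manifolds, measured by algebraic torsion \cite{LW}.
\item In dimensions at least five, Bowden--Crowley--Stipsicz \cite{BCS} found a maximal element for the underlying topological problem about almost contact manifolds. Lazarev \cite{La} constructed common upper bounds for {\em finite} collections of contact structures.
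\item Baykur--Van Horn-Morris \cite{BV1,BV2} found contact three-manifolds whose Stein fillings have unbounded Euler characteristic (see also \cite{DKP,BMV}).
\end{itemize}
The last item is the closest to our work. Maximality asks for a good deal more, namely that the fillings contain any prescribed domain.

\begin{observation}\label{obs}
Let $Y$ be a maximal contact three-manifold. Then every four-dimensional Liouville (resp. Weinstein) domain is a subdomain of a Liouville (resp. Weinstein) filling of $Y$. In particular, $b_2^+$ is unbounded on the Weinstein fillings of $Y$.
\end{observation}

\NI Here we use that $b_2^+$ cannot decrease under codimension zero embeddings. For the same reason, no single four-dimensional Liouville domain contains all of the others, so a universal boundary is the most one can hope for. In view of the examples studied in \cite{GS}, we also pose:

\begin{problem}\label{prob:div}
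Which divisor complements in complex surfaces have maximal boundary?
\end{problem}

\subsection{Main results}

From now on, contact manifolds are closed, cooriented and three-dimensional. We also take them to be connected, which costs nothing since components can be joined by one-handles. For $p,q,r\geq 2$, let $M(p,q,r)$ denote the link of $x^p+y^q+z^r=0$ with its canonical contact structure. Our main result answers Question~\ref{q:max} in dimension three.

\begin{thm}\label{thm:main}
Every contact three-manifold can be turned into $M(2,3,15)$ by a finite sequence of Legendrian surgeries. In particular, $M(2,3,15)$ is maximal.
\end{thm}

\NI Read backwards, this says that every contact three-manifold arises from $M(2,3,15)$ by contact $(+1)$-surgeries. In the theorem of Ding--Geiges \cite{DG}, which starts from the standard sphere, surgeries of both signs are used.

\begin{example}
Raising an exponent of $M(p,q,r)$ is realized by Legendrian surgery (see \S\ref{subsec:braids}). Hence $M(p,q,r)$ is maximal whenever $p\geq2$, $q\geq3$ and $r\geq15$, and any two of these manifolds are obtained from each other by Legendrian surgeries. So $\preceq$ is far from antisymmetric, even on Brieskorn homology spheres.
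\end{example}

We turn to Problem~\ref{prob:div}. Let $\Sigma_{g,n}$ be the compact oriented surface of genus $g$ with $n\geq1$ boundary components, viewed as a Weinstein domain. Let $Y_{g,n}$ be the prequantization circle bundle of Euler number $-n$ over the closed surface of genus $g$.

\begin{thm}\label{thm:class}\hfill
\begin{enumerate}[label=(\alph*)]
\item The manifold $Y_{g,n}$ is maximal if and only if $n<2g-2$.
\item The boundary of $\Sigma_{g,n}\times\Sigma_{g',n'}$ is maximal if and only if $gg'\geq2$.
\end{enumerate}
In each of the remaining cases, every Liouville filling has $b_2^+\leq3$.
\end{thm}

If $D$ is a smooth ample curve of genus $g$ in a projective surface, then the complement of a neighborhood of $D$ has boundary $Y_{g,D\cdot D}$. By the adjunction formula we get:

\begin{cor}\label{cor:div}
Let $D$ be a smooth ample curve in a smooth complex projective surface $V$. The contact boundary of its complement is maximal if and only if $K_V\cdot D>0$. In particular this holds for every $D$ if $V$ has positive Kodaira dimension.
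\end{cor}

\begin{example}
The boundary of a generic affine surface of degree $d$ in $\C^3$ is maximal exactly when $d\geq5$, since here $K_V\cdot D=d(d-4)$.
\end{example}

\begin{cor}\label{cor:sing}
The link of every isolated hypersurface singularity in $\C^3$ of multiplicity at least five is maximal.
\end{cor}

\begin{cor}\label{cor:closed}
Let $X$ be any four-dimensional Liouville domain. There is a closed symplectic four-manifold $(V,\omega)$ with $[\omega]^2=K_V\cdot[\omega]=1$, and a symplectic surface $D\subset V$ of genus two which is Poincar\'e dual to $[\omega]$, such that the complement of a neighborhood of $D$ is a Liouville domain containing a rescaled copy of $X$ as a subdomain.
\end{cor}

\begin{remark}[on complexity]
Suppose that a measure of complexity for four-dimensional Weinstein domains takes values in a partially ordered set, is monotone under Weinstein embeddings, and depends only on the contact boundary. By Observation~\ref{obs} it has a largest value. This value is attained on all generic affine surfaces of degree at least five, and on all products as in Theorem~\ref{thm:class}(b) with $gg'\geq2$. Any higher genus obstruction to embeddings between these domains must therefore depend on the filling, as the invariants of \cite{GS} are allowed to do.
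\end{remark}

\subsubsection{Constructions}

Theorem~\ref{thm:main} follows by applying the next result twice.

\begin{thm}\label{thm:genus}
If $Y$ is supported by an open book with page $\Sigma_{g,2}$ for some $g\geq1$, then $Y$ can be turned into $M(2,3,6g+9)$ by Legendrian surgeries.
\end{thm}

\NI The target does not depend on the monodromy of $Y$, and it has an open book of genus one whatever the value of $g$. These two features have different origins. For the first, we show that a single product of eight Dehn twists on $\Sigma_{g+1,1}$ dominates the whole mapping class group of $\Sigma_{g,2}$. This rests on a commutator identity of Baykur--Korkmaz--Monden \cite{BKM}, which also drives \cite{BV1,BV2,DKP,BMV} (see Remark~\ref{rmk:credit}). For the second, we pass upward to the double cover of $S^3$ branched along a link which is braided about two different axes. It has many strands with respect to one axis, and three with respect to the other.

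\subsubsection{Obstructions}

The negative statements in Theorem~\ref{thm:class} follow from Seiberg--Witten theory by an argument of Li--Mak--Yasui \cite{LMY}. The same argument shows that the complements of curves in $\CP^2$ studied in \cite{GS} never have maximal boundary. A planar contact manifold is not maximal either, since its fillings are negative definite \cite{Et1}. Thus genus one is the smallest possible genus of an open book for a maximal manifold.

\medskip

In \S\ref{sec:stage} we collect standard facts about open books and mapping class groups. In \S\ref{sec:max} we prove Theorems~\ref{thm:genus} and~\ref{thm:main}. In \S\ref{sec:I} we build the cobordisms needed for Theorem~\ref{thm:class}, and in \S\ref{sec:II} we supply the obstructions and deduce the corollaries. We end in \S\ref{sec:ext} with some open questions.

\section{Setting the stage}\label{sec:stage}

\subsection{Open books}

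Let $S$ be a compact connected oriented surface with nonempty boundary, and let $\Mod(S)$ be its mapping class group relative to the boundary. We compose from right to left, and put $[a,b]=aba^{-1}b^{-1}$. The right-handed Dehn twist about a curve $c$ is denoted by $t_c$, and $t_{\bdy S}$ is the product of the twists about all boundary components. Mapping classes of a subsurface are extended by the identity without comment.

\begin{definition}
For $\phi,\phi'\in\Mod(S)$, we write $\phi\leq\phi'$ if $\phi^{-1}\phi'$ is a possibly empty product of right-handed Dehn twists.
\end{definition}

\NI Since a conjugate of a right-handed twist is again one, this relation is preserved by multiplication on either side. In particular, inequalities can be multiplied together and conjugated, and deleting a right-handed twist anywhere in a word gives a smaller element.

Let $\OB(S,\phi)$ be the contact manifold supported by the open book with page $S$ and monodromy $\phi$. Conjugating $\phi$ does not change it. We write $Y\surg Y'$ if $Y'$ is obtained from $Y$ by a finite sequence of Legendrian surgeries, which implies $Y\preceq Y'$.

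\begin{lemma}[see \cite{Gi,Et2}]\label{lem:ob}\hfill
\begin{enumerate}[label=(\alph*)]
\item Suppose that $S'$ is obtained from $S$ by attaching a one-handle, and let $\phi\in\Mod(S)$. Then $\OB(S,\phi)\preceq\OB(S',\phi)$. If a simple closed curve $c\subset S'$ crosses the cocore of the handle exactly once, then $\OB(S,\phi)\cong\OB(S',\phi t_c)$.
\item If $\phi\leq\phi'$, then $\OB(S,\phi)\surg\OB(S,\phi')$.
\item Every contact manifold has the form $\OB(\Sigma_{g,2},\phi)$ with $g\geq1$.
\end{enumerate}
\end{lemma}

\NI The second operation in (a) is positive stabilization. Part (b) is usually stated for twists about homologically nontrivial curves. This suffices, because a nullhomologous curve bounds a subsurface, and so its twist is either trivial or a product of right-handed nonseparating twists by \eqref{eq:chain} below. Part (c) follows from Giroux's existence theorem by stabilizing.

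\subsection{Chains and braids}\label{subsec:braids}

Our reference for mapping class groups is \cite{FM}. A {\em chain} is a sequence of simple closed curves $\gamma_1,\dots,\gamma_m$ in which consecutive curves meet transversely in one point and all other pairs are disjoint. Its {\em chain word} is $\psi=t_{\gamma_1}\cdots t_{\gamma_m}$. Since $t_{\gamma_i}t_{\gamma_{i+1}}(\gamma_i)=\gamma_{i+1}$, we have
\begin{align}\label{eq:shift}
\psi(\gamma_i)=\gamma_{i+1}\qquad\text{for } 1\leq i<m
\end{align}
as unoriented isotopy classes. If $N$ is a regular neighborhood of the chain, the chain relation says that
\begin{align}\label{eq:chain}
\psi^{m+1}=t_{\bdy N}\quad(m\text{ odd}),\qquad\qquad \psi^{2m+2}=t_{\bdy N}\quad(m\text{ even}).
\end{align}
By the classification of surfaces, any two chains of the same even length in $\Sigma_{g,1}$ differ by a mapping class.

Let $F_m$ be the double cover of the disk branched at real points $p_1<\dots<p_m$. Thus $F_{2g+1}\cong\Sigma_{g,1}$ and $F_{2g+2}\cong\Sigma_{g,2}$. The segments $[p_i,p_{i+1}]$ lift to a chain $c_1,\dots,c_{m-1}$ with regular neighborhood $F_m$, and we abbreviate $t_i:=t_{c_i}$. The surface $F_{m+1}$ is obtained from $F_m$ by attaching a one-handle whose cocore is crossed once by $c_m$. The braid group $B_m$ maps to $\Mod(F_m)$ by $\sigma_i\mapsto t_i$, and we use the same symbol for a braid and its image. Put
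\begin{align*}
\psi_m:=\sigma_1\cdots\sigma_{m-1}\in B_m,\qquad \nu_m:=\sigma_m\cdots\sigma_1\sigma_1\cdots\sigma_m\in B_{m+1}.
\end{align*}
The braid $\psi_m$ rotates $m$ points on a circle by one step. In $\nu_m$ the last strand travels once around all of the others, so $\nu_m$ commutes with $B_m$. Comparing full twists gives
\begin{align}\label{eq:full}
\psi_{m+1}^{m+1}=\psi_m^m\,\nu_m.
\end{align}

The double cover of the standard $S^3$ branched along a transverse link carries a contact structure, which depends only on the transverse isotopy class of the link. For the closure of a braid $\beta\in B_m$, this contact manifold is $\OB(F_m,\beta)$ (see \cite{Pl}).

By \cite{CNP}, the contact structure on $M(p,q,r)$ is supported by the Milnor open book of the function $z$. Its page is the Milnor fiber of $x^p+y^q$, and its monodromy is the $r$th power of the monodromy of $x^p+y^q$, which is a product of right-handed twists. Hence $M(p,q,r)\surg M(p,q,r+1)$, and likewise for the other exponents. As a special case,
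\begin{align}\label{eq:brieskorn}
M(2,3,r)\cong\OB(F_3,\psi_3^r).
\end{align}
We also recall that $Y_{g,n}\cong\OB(\Sigma_{g,n},t_{\bdy\Sigma_{g,n}})$ (see \cite{Ga}).

\subsection{Lefschetz fibrations over other bases}

The following is needed only for Theorem~\ref{thm:class}(b).

\begin{lemma}\label{lem:lf}
Let $\pi:E\to B$ be a Lefschetz fibration with nonseparating vanishing cycles, trivialized near the boundary of the fibers. Assume that the base $B$ and the fiber $S$ are compact connected surfaces with nonempty boundary. Then $E$ is a Weinstein domain after rounding corners, and:
\begin{enumerate}[label=(\alph*)]
\item The contact manifold $\bdy E$ depends only on $B$, $S$, and the monodromies along $\bdy B$. If $B$ is a disk it is the corresponding open book. If these monodromies are trivial it is the boundary of the product $B\times S$.
\item If $\Delta\subset B$ is a disk with all critical values in its interior, then $\bdy(\pi^{-1}(\Delta))\preceq\bdy E$.
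\end{enumerate}
\end{lemma}

\begin{proof}
The Weinstein structure and part (a) come from the theory of spinal open books (see \cite{BV1} and its appendix, or \cite{LVW}). The structure is defined by an almost complex structure making $\pi$ holomorphic, together with a strictly plurisubharmonic function $f+C\varphi\circ\pi$. Here $f$ is strictly subharmonic on the fibers, $\varphi$ is strictly subharmonic on $B$, and $C$ is large.

For (b), choose $\varphi$ so that $\Delta$ is a regular sublevel set. The same data then define the structure on $\pi^{-1}(\Delta)$, so for large $C$ the Liouville vector field points out of both $\pi^{-1}(\Delta)$ and $E$. After shrinking the former slightly along the flow, the region between them is a Liouville cobordism whose Liouville vector field is a gradient. Perturb the function to be Morse, and adjust it along flow lines near the two ends so that it is constant on each. The result is a Weinstein cobordism.
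\end{proof}

\section{A maximal contact manifold}\label{sec:max}

Throughout this section we fix $g\geq1$ and put
\begin{align*}
r:=2g+3,\qquad R:=F_{r-1}\cong\Sigma_{g,2},\qquad S:=F_r\cong\Sigma_{g+1,1}.
\end{align*}
Let $d,e\subset R$ be curves parallel to the two boundary components. The surface $S$ is obtained from $R$ by attaching a one-handle which joins these components.

\subsection{Absorbing the monodromy}

\begin{lemma}\label{lem:cofinal}
For every $\phi\in\Mod(R)$ there is some $m\geq1$ with $\phi\leq\psi_{r-1}^m$.
\end{lemma}

\begin{proof}
By \eqref{eq:chain} we have $t_{\bdy R}=t_dt_e=\psi_{r-1}^{2g+2}\geq t_1$. Since $t_{\bdy R}$ is central, conjugating gives $t_{\bdy R}\geq t_c$ for every nonseparating curve $c$. Evidently also $t_{\bdy R}\geq t_d$ and $t_{\bdy R}\geq t_e$, and $t_{\bdy R}$ is larger than any left-handed twist. As $g\geq1$, the nonseparating twists and $t_d,t_e$ generate $\Mod(R)$. If $\phi$ has word length $l$ in these generators, then $\phi\leq t_{\bdy R}^{\,l}$.
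\end{proof}

We next introduce two more curves in $S$. For $j\in\{1,3\}$, take the vertical segment from the branch point $p_j$ up to the boundary of the disk. Its preimage in $R$ is an arc joining the two boundary components. These two arcs are disjoint. The first crosses $c_1$ once and misses $c_3$, while the second crosses $c_3$ once and misses $c_1$. Slide their endpoints along $\bdy R$ into the feet of the one-handle. Two points on a circle can be brought into an interval in either order, so we can close up the arcs with two parallel copies of the core.

This produces disjoint simple closed curves $b_1,b_3\subset S$, each of which crosses $d$, $e$ and the cocore exactly once. The curves $c_1,c_3,d,e$ are pairwise disjoint, and therefore
\begin{align*}
(b_1,e,b_3,c_3)\qquad\text{and}\qquad(c_1,b_1,d,b_3)
\end{align*}
are chains. Let $u:=t_{b_1}t_et_{b_3}t_3$ and $v:=t_1t_{b_1}t_dt_{b_3}$ be their chain words, and put
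\begin{align*}
h:=uv,\qquad w:=t_1t_d^{-1},\qquad \zeta:=t_dt_et_1^{-1}t_3^{-1}.
\end{align*}

\begin{lemma}\label{lem:comm}
We have $\zeta\geq\psi_{r-1}$, and $\zeta^m=[h,w^m]$ for all $m\in\Z$.
\end{lemma}

\begin{proof}
Since $t_1t_3\leq\psi_{r-1}$, we have $\zeta\geq\psi_{r-1}^{2g+2}\psi_{r-1}^{-1}\geq\psi_{r-1}$.

By \eqref{eq:shift}, $v$ sends the pair $(c_1,d)$ to $(b_1,b_3)$, and $u$ sends $(b_1,b_3)$ to $(e,c_3)$. Hence $hwh^{-1}=t_et_3^{-1}$. The twists $t_1,t_3,t_d,t_e$ commute, so
\begin{align*}
[h,w^m]=(t_et_3^{-1})^m(t_dt_1^{-1})^m=\zeta^m. &\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:absorb}
For every $\phi\in\Mod(R)$ we have $\OB(R,\phi)\surg\OB(S,h)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:cofinal} and~\ref{lem:comm}, we have $\phi\leq\zeta^m$ for some $m$. Put $b:=w^m(b_1)$. Since $h\geq t_{b_1}$,
\begin{align}\label{eq:absorb}
h=[h,w^m]\cdot w^mhw^{-m}\geq\zeta^mt_b\geq\phi\, t_b.
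\end{align}
As $w$ is supported in $R$, the curve $b$ still crosses the cocore exactly once. Lemma~\ref{lem:ob} now gives $\OB(R,\phi)\cong\OB(S,\phi t_b)\surg\OB(S,h)$.
\end{proof}

\begin{remark}\label{rmk:credit}
For $g=1$, the fact that all powers of $\zeta$ are both positive words and commutators is from \cite{BKM}. Combining this with a positive conjugating element, as in the equality in \eqref{eq:absorb}, is the method of \cite{BV2,DKP,BMV} for producing arbitrarily long factorizations. What we add here is that the powers of $\zeta$ are cofinal in $\Mod(R)$, and that $h$ can be taken to be a product of two chain words.
\end{remark}

\subsection{Passing to a branched cover}

\begin{prop}\label{prop:cover}
We have $\OB(S,h)\surg\OB(F_{r+1},\psi_r\nu_r^2)$.
\end{prop}

\begin{proof}
Every chain of length four in $S$ is the image of $(c_1,c_2,c_3,c_4)$ under a mapping class. So there are $f_1,f_2\in\Mod(S)$ with $u\leq f_1\psi_rf_1^{-1}$ and $v\leq f_2\psi_rf_2^{-1}$. Setting $f:=f_2^{-1}f_1$, we get
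\begin{align*}
f_2^{-1}hf_2\leq f\psi_rf^{-1}\cdot\psi_r.
\end{align*}
Moreover $\psi_rt_r=t_1\cdots t_r$ is a subword of $\nu_r^2$. Lemma~\ref{lem:ob} therefore gives
\begin{align*}
\OB(S,h)&\surg\OB(S,\,f\psi_rf^{-1}\cdot\psi_r)\\
&\cong\OB(F_{r+1},\,f\psi_rf^{-1}\cdot\psi_rt_r)\\
&\surg\OB(F_{r+1},\,f\psi_rf^{-1}\cdot\nu_r^2).
\end{align*}
Since $r$ is odd, \eqref{eq:full} and \eqref{eq:chain} show that in $\Mod(F_{r+1})$ we have
\begin{align*}
\nu_r^2=\psi_{r+1}^{2r+2}\,\psi_r^{-2r}=t_{\bdy F_{r+1}}^2\,t_{\bdy S}^{-1}.
\end{align*}
This element commutes with all of $\Mod(S)$, and in particular with $f$. The last monodromy above thus equals $f(\psi_r\nu_r^2)f^{-1}$.
\end{proof}

\subsection{Changing the braid axis}

The following is a transverse version of a simple case of the duality for Lorenz links \cite{BK}.

\begin{lemma}\label{lem:axis}
For all $k,l\geq2$ we have $\OB(F_{l+1},\psi_l\nu_l^k)\cong\OB(F_{k+1},\psi_k\nu_k^l)$.
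\end{lemma}

\begin{proof}
On the unit sphere in $\C^2$, put $\rho=|z_1|^2$ and $\theta_j=\arg z_j$. The standard contact form is $\rho\, d\theta_1+(1-\rho)\,d\theta_2$. For $0<a<a'<1$, consider the knots
\begin{align*}
L&:=\{\rho=a,\ (\theta_1,\theta_2)=(\tau,k\tau)\;:\;\tau\in\R/2\pi\Z\},\\
L'&:=\{\rho=a',\ (\theta_1,\theta_2)=(l\tau,\tau)\;:\;\tau\in\R/2\pi\Z\}.
\end{align*}
Both angles increase along both knots. Hence $L\cup L'$ is a transverse link, whose transverse isotopy class is independent of $a$ and $a'$.

If $a$ and $a'$ are close to $0$, the link is a closed braid in a thin neighborhood of the transverse unknot $\{z_1=0\}$. The disk at angle $\theta_2$ meets $L$ in the $k$ points $z_1=\sqrt a\,e^{i(\theta_2+2\pi j)/k}$, and it meets $L'$ in the point $z_1=\sqrt{a'}\,e^{il\theta_2}$. As $\theta_2$ runs from $0$ to $2\pi$, the inner $k$ points rotate by one step and the outer point goes around them $l$ times. So the braid is $\psi_k\nu_k^l$.

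If $a$ and $a'$ are close to $1$, the same description applies with $z_1$ and $z_2$ interchanged. Now $L'$ contributes $l$ inner points, and $L$ contributes one outer point which goes around them $k$ times. So the braid is $\psi_l\nu_l^k$. The two closed braids are transversely isotopic, and we conclude by taking double branched covers.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Write $Y=\OB(R,\phi)$. By Propositions~\ref{prop:absorb} and~\ref{prop:cover} and Lemma~\ref{lem:axis},
\begin{align*}
Y\surg\OB(S,h)\surg\OB(F_{r+1},\psi_r\nu_r^2)\cong\OB(F_3,\psi_2\nu_2^r).
\end{align*}
By \eqref{eq:full} we have $\psi_2\nu_2^r\leq(\psi_2^2\nu_2)^r=\psi_3^{3r}$. So \eqref{eq:brieskorn} gives $Y\surg M(2,3,3r)$, and $3r=6g+9$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:ob}(c) and Theorem~\ref{thm:genus}, any $Y$ satisfies $Y\surg M(2,3,N)$ for some $N$. Stabilizing the open book \eqref{eq:brieskorn} once gives an open book for $M(2,3,N)$ with page $F_4\cong\Sigma_{1,2}$. Applying Theorem~\ref{thm:genus} again, now with $g=1$, gives $M(2,3,N)\surg M(2,3,15)$.
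\end{proof}

\section{Divisor complements I: constructions}\label{sec:I}

Here we prove the ``if'' statements in Theorem~\ref{thm:class}. In each case it is enough to find a Weinstein cobordism from $M(2,3,15)$.

\subsection{Products of surfaces}

\begin{prop}\label{prop:prod}
If $gg'\geq2$, then the boundary of $\Sigma_{g,n}\times\Sigma_{g',n'}$ is maximal.
\end{prop}

\begin{proof}
Such a product contains $\Sigma_{1,1}\times\Sigma_{2,1}$ as a Weinstein subdomain, so it suffices to treat the latter. We use the notation of \S\ref{sec:max} with $R=F_4$ and $S=F_5\cong\Sigma_{2,1}$. Write $M(2,3,15)=\OB(R,\phi)$ and choose $m\geq1$ with $\phi\leq\zeta^m$. By Lemma~\ref{lem:ob},
\begin{align*}
M(2,3,15)\preceq\OB(S,\phi)\preceq\OB(S,\zeta^m).
\end{align*}
Since $\zeta^m\geq1$ and $\bdy S$ is connected, $\zeta^m$ is the monodromy of a Lefschetz fibration over a disk $\Delta$ with fiber $S$ and nonseparating vanishing cycles. Enlarge $\Delta$ to $\Sigma_{1,1}$ by attaching two one-handles, and extend the fibration over them with monodromies $w^m$ and $h$. By Lemma~\ref{lem:comm}, the monodromy along the boundary of the new base is $[w^m,h]\,\zeta^m=1$. Lemma~\ref{lem:lf} then gives $\OB(S,\zeta^m)\preceq\bdy(\Sigma_{1,1}\times S)$.
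\end{proof}

\subsection{An open book on the boundary of a product}\label{subsec:horizontal}

Fix $g\geq2$, and put $T:=F_3\cong\Sigma_{1,1}$ and $B:=\Sigma_{0,g}$. Give $T$ a Weinstein structure with skeleton $c_1\cup c_2$, and give $B$ one with a single zero-handle. Let $T_0\subset T$ be a small regular neighborhood of $c_1\cup c_2$. The next lemma describes an instance of the open books of Gay \cite{Ga}. We give the construction because we need to know the position of the pages.

\begin{lemma}\label{lem:horizontal}
The boundary of $T\times B$ is supported by an open book with page $\Sigma=\Sigma_{g,2g}$ and monodromy $t_{\bdy\Sigma}\,t_{s_1}^{-1}\cdots t_{s_g}^{-1}$. Here the $s_i$ are disjoint, and each cuts off a subsurface of genus one containing exactly one component of $\bdy\Sigma$. For $b$ in the $i$th component of $\bdy B$, the surface $T_0\times\{b\}$ lies in a page, inside the subsurface cut off by $s_i$.
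\end{lemma}

\begin{proof}
Near the boundary, write the Liouville forms of $T$ and $B$ as $\rho_1d\theta_1$ and $\rho_2d\theta_2$, with $\theta_j\in\R/2\pi\Z$. Round the corners of $T\times B$ in the $(\rho_1,\rho_2)$-plane. The boundary then consists of $\bdy T\times B$, of $T\times\bdy B$, and of $g$ thickened tori joining them. Up to a positive factor, the Reeb vector field is $\bdy_{\theta_1}$ on the first piece and $\bdy_{\theta_2}$ on the second. On a thickened torus it is $(1-\chi)\bdy_{\theta_1}+\chi\bdy_{\theta_2}$, where $\chi$ runs from $0$ to $1$ across the interval factor.

Choose functions $u_1:T\to\C$ and $u_2:B\to\C$ which equal $e^{i\theta_1}$ and $e^{i\theta_2}$ on the collars containing the rounded corners, and whose zeros are all nondegenerate and positive. Then $u_1$ has one zero and $u_2$ has $g$ zeros, and we can arrange $u_1\equiv1$ on $T_0$. On the boundary of $T\times B$, the function $u_1u_2$ vanishes along $2g$ Reeb orbits. Elsewhere its argument strictly increases along the Reeb flow. Since the zeros are positive, the Reeb direction orients these orbits as the boundary of the level sets of $\arg(u_1u_2)$. So we obtain a supporting open book, and each $T_0\times\{b\}$ lies in a page.

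A page meets $\bdy T\times B$ in a copy of $B$ with $g$ punctures. It meets each component of $T\times\bdy B$ in a copy of $T$ with one puncture, and each thickened torus in an annulus, whose core we call $s_i$. The return map of the Reeb flow is the identity outside of these annuli, and it is a single Dehn twist on each of them. Near a binding component, we must interpolate from the Reeb direction to the meridian direction, and this contributes a single boundary twist.

Let $\eps,\eps'\in\{\pm1\}$ be the signs of the boundary twists and of the twists about the $s_i$. These depend only on the local models, so we may compute them with both $T$ and $B$ replaced by disks. In that case we can take $u_1u_2=z_1z_2$ up to a positive factor. The binding is the positive Hopf link, whose monodromy is one right-handed twist of an annulus. Hence $2\eps+\eps'=1$, so $\eps=1$ and $\eps'=-1$.
\end{proof}

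\subsection{Prequantization bundles}

In $\Sigma=\Sigma_{g,n}$, let $\kappa$ be a curve bounding a one-holed torus. Let $s$ be a curve which, together with $\kappa$ and one boundary component $\delta$, bounds a pair of pants outside of this torus. This configuration is unique up to diffeomorphism. For $k\geq0$, put
\begin{align*}
Z(g,n,k):=\OB(\Sigma,\;t_{\bdy\Sigma}\,t_s^{-1}\,t_\kappa^k).
\end{align*}

\begin{lemma}\label{lem:Z1}
For $g\geq2$ and $k\geq1$ we have $M(2,3,6k)\preceq Z(g,2g,k)$.
\end{lemma}

\begin{proof}
Keep the notation of \S\ref{subsec:horizontal}, and let $\Delta\subset B$ be the zero-handle. Choose a short arc $I$ in the first component of $\bdy B$ which flows into $\Delta$ under the backward Liouville flow. Let $\Lambda$ be a Legendrian link consisting of $12k$ curves of the form $c_i\times\{b\}$, at distinct points $b\in I$, arranged so as to spell the word $(t_1t_2)^{6k}=t_{\bdy T_0}^k$. Let $W$ be the result of attaching two-handles to $T\times B$ along $\Lambda$. The components of $\Lambda$ lie on pages of the open book of Lemma~\ref{lem:horizontal}. Taking $\kappa=\bdy T_0$ and $s=s_1$, we find
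\begin{align*}
\bdy W\cong\OB(\Sigma,\;t_{\bdy\Sigma}\,t_{s_1}^{-1}\cdots t_{s_g}^{-1}\,t_\kappa^k)\surg Z(g,2g,k).
\end{align*}

The Liouville flow of $T$ preserves $c_1$ and $c_2$. So the backward flow of $T\times B$ carries $\Lambda$ to a link of the same form in $\bdy(T\times\Delta)=\OB(T,1)$. We can therefore attach these $12k$ handles to $T\times\Delta$ first, and the remaining handles of $T\times B$ afterwards. This exhibits a Weinstein subdomain of $W$ with boundary $\OB(F_3,\psi_3^{6k})\cong M(2,3,6k)$.
\end{proof}

\begin{lemma}\label{lem:Z2}
For $g,n\geq2$ and $k\geq1$ we have $Z(g,n,k)\cong Z(g,n-1,k-1)$.
\end{lemma}

\begin{proof}
Pick a second boundary component $\delta'$, and a curve $s'$ such that $s,\delta',s'$ bound a pair of pants on the other side of $s$. The two pairs of pants form a four-holed sphere with boundary $\kappa,\delta,\delta',s'$. The lantern relation in it reads
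\begin{align*}
t_{\delta_0}t_ct_s=t_\kappa t_\delta t_{\delta'}t_{s'},
\end{align*}
where $\delta_0$ encloses $\delta$ and $\delta'$, and $c$ encloses $\kappa$ and $\delta'$.

Let $\Sigma'\cong\Sigma_{g,n-1}$ be the result of removing from $\Sigma$ the pair of pants bounded by $\delta_0,\delta,\delta'$. Then $\Sigma$ is obtained from $\Sigma'$ by attaching a one-handle. Its cocore joins $\delta$ to $\delta'$ and is crossed once by $c$. The twists on the right side of the lantern relation commute with those on the left, so
\begin{align*}
t_{\bdy\Sigma}\,t_s^{-1}\,t_\kappa^k=\left(t_{\bdy\Sigma'}\,t_{s'}^{-1}\,t_\kappa^{k-1}\right)t_c.
\end{align*}
In $\Sigma'$ the curves $s',\kappa,\delta_0$ bound a pair of pants. Thus the open book defining $Z(g,n,k)$ is a positive stabilization of the one defining $Z(g,n-1,k-1)$.
\end{proof}

\begin{prop}\label{prop:preq}
For $g\geq2$ and $1\leq n<2g$, we have $M(2,3,6(2g-n))\preceq Y_{g,n}$. In particular, $Y_{g,n}$ is maximal if $n<2g-2$.
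\end{prop}

\begin{proof}
Put $k:=2g-n$. By Lemma~\ref{lem:Z1} and $k$ applications of Lemma~\ref{lem:Z2},
\begin{align*}
M(2,3,6k)\preceq Z(g,2g,k)\cong Z(g,n,0)\surg Y_{g,n},
\end{align*}
where the last step adds the twist $t_s$. If $n<2g-2$, then $g\geq2$ and $6k\geq18$, so $M(2,3,15)\preceq M(2,3,6k)$.
\end{proof}

\section{Divisor complements II: obstructions}\label{sec:II}

\subsection{Bounding the fillings}

Let $(N,\omega)$ be a symplectic cap of $Y$, with a primitive $\lambda$ of $\omega$ near the boundary inducing the contact structure. The pair $(\omega,\lambda)$ defines a class in $H^2(N,\bdy N;\R)$. Let $A\in H_2(N;\R)$ be its Poincar\'e--Lefschetz dual. The following argument is from \cite{LMY}.

\begin{lemma}\label{lem:cap}
If $c_1(N)\cdot A\geq0$, then every Liouville filling $W$ of $Y$ has $b_2^+(W)\leq3$. Hence $Y$ is not maximal.
\end{lemma}

\begin{proof}
After scaling $W$ down and inserting a piece of the symplectization, we can glue it to $N$ so that the Liouville forms match. We get a closed symplectic manifold $(V,\omega)$ with $[\omega]$ dual to $A$, and so $K_V\cdot[\omega]\leq0$. Suppose $b_2^+(V)>1$. By Taubes \cite{Ta} we have $K_V\cdot[\omega]\geq0$, with equality only if $K_V$ is torsion. A closed symplectic four-manifold with torsion canonical class has $b_2^+\leq3$, by Bauer \cite{Ba} and Li \cite{Li}. So in all cases $b_2^+(W)\leq b_2^+(V)\leq3$. The last claim follows from Observation~\ref{obs}.
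\end{proof}

\NI For example, for the complement of a normal crossing curve in $\CP^2$, the class $A$ is a positive combination of the components of the curve, and hence $c_1(N)\cdot A>0$.

\subsection{Completing the classification}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Propositions~\ref{prop:prod} and~\ref{prop:preq}, it remains to apply Lemma~\ref{lem:cap} in the other cases.

The manifold $Y_{g,n}$ is capped by the symplectic disk bundle of Euler number $n$ over a surface $D$ of genus $g$. Here $A$ is a positive multiple of $[D]$, and $c_1(N)\cdot[D]=2-2g+n$. This is nonnegative if $n\geq2g-2$.

For the product, fill in the boundary circles of the two factors to get closed surfaces of areas $a$ and $a'$. Let $N$ be the complement of $\Sigma_{g,n}\times\Sigma_{g',n'}$ in their product. Then
\begin{align*}
c_1(N)\cdot A=a(2-2g')+a'(2-2g).
\end{align*}
This vanishes if $g=g'=1$. Rescaling one factor does not change the contact boundary. So if $g=0$ we can take $a'\gg a$, which makes the expression positive, and similarly if $g'=0$.
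\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
Let $G$ define the singularity, with Milnor ball $U$, and put $G_\eps:=G+\eps(x^5+y^5+z^5)$. For small $\eps\neq0$, the quintic part of $G_\eps$ defines a smooth plane curve. The singularity of $G_\eps$ at the origin is then resolved by a single curve of genus $6$ and self-intersection $-5$, just as for the cone over a smooth quintic. An oriented three-manifold has at most one Milnor fillable contact structure \cite{CNP}, so the link of this singularity is $Y_{6,5}$. This is maximal by Theorem~\ref{thm:class}.

Let $U'\subset U$ be a Milnor ball for $G_\eps$. For small generic $\eta$, the part of $\{G_\eps=\eta\}$ between $\bdy U'$ and $\bdy U$ is a Stein cobordism. By Gray stability its ends are $Y_{6,5}$ and the link of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
By Theorem~\ref{thm:class} and Observation~\ref{obs}, $X$ is a subdomain of a Liouville filling of $Y_{2,1}$. Cap this filling with the disk bundle as above, and rescale so that $[\omega]$ is dual to the zero section $D$. Then $[\omega]^2=D\cdot D=1$, and $K_V\cdot[\omega]=1$ by adjunction.
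\end{proof}

\section{Possible extensions}\label{sec:ext}

\subsubsection*{Higher dimensions}
Our proof does not answer Question~\ref{q:max} in dimensions five and above. Lemma~\ref{lem:comm} uses that the boundary twist of $R$ splits into two factors, each conjugate in $\Mod(S)$ to a twist in the interior of $R$. A Weinstein page of dimension at least four has connected boundary, and we know of no substitute for this splitting.

\subsubsection*{The threshold}
By Proposition~\ref{prop:preq} we have $M(2,3,12)\preceq Y_{2,2}$, so $M(2,3,r)$ is not maximal for $r\leq12$. This leaves open the cases $r=13$ and $r=14$. More generally, Theorem~\ref{thm:class} suggests the following.

\begin{question}
If a contact three-manifold has Weinstein fillings with arbitrarily large $b_2^+$, must it be maximal?
\end{question}

\subsubsection*{Complexity of fillings}
By Observation~\ref{obs}, the fillings of $M(2,3,15)$ are cofinal among four-dimensional Liouville domains ordered by embedding. It would be interesting to find obstructions to Liouville embeddings between these fillings which go beyond smooth topology. They form a natural testing ground for the higher genus invariants proposed in \cite{GS}.

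\end{document}
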